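\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\Coh}{\mathrm{Coh}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\sur}{\mathrm{sur}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
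\newcommand{\sS}{\mathsf S}
\newcommand{\sB}{\mathsf B}
\newcommand{\sN}{\mathsf N}
\newcommand{\bh}{\widehat\beta}

\begin{document}
\title{A blowup formula for Donaldson--Thomas invariants of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y$ be the blowup of a smooth projective threefold $X$ along a smooth curve. We express every descendent Donaldson--Thomas invariant of $Y$ through those of $X$, as a sum over partitions of products of two explicit residue operators. Nothing is assumed about the threefold, the normal bundle, the curve class or the insertions. The formula can be inverted, so the descendent theories of birational threefolds determine each other. If $K_X$ has degree zero on the centre, for example if $X$ is Calabi--Yau, the partition function in pulled-back classes changes by a universal factor, which we compute as a sum of hook products. The proof is a wall-crossing argument for factorizations of a map of sheaves on the centre.
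\end{abstract}

\tableofcontents

\section{Introduction}

A blowup formula describes how an enumerative theory responds to the simplest birational modification. General formulae of this kind are known for sheaves on surfaces and for quantum cohomology. In this paper we prove one for the Donaldson--Thomas theory of ideal sheaves on an arbitrary smooth complex projective threefold.

\paragraph{Donaldson--Thomas invariants.}
For a smooth projective variety $Z$ and a $K$-theory class $F$ on $B\times Z$, the \emph{descendents} of $F$ are the classes
\[
\ch_k(\gamma)=\pr_{B*}\bigl(\ch_k(F)\cdot\gamma\bigr)\in H^*(B,\mathbb Q),\qquad \gamma\in H^*(Z,\mathbb Q).
\]
A \emph{descendent polynomial} $D$ is a polynomial in these symbols, and $D(F)$ denotes its value on $F$.

Let $X$ be a smooth connected projective threefold. The Hilbert scheme $I_n(X,\beta)$ of subschemes of dimension at most one, class $\beta$ and Euler characteristic $n$ has a virtual class \cite{Tho,MNOP}. Writing $J$ for its universal ideal, put
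\[
\langle D\rangle^X_{n,\beta}=\int_{[I_n(X,\beta)]^{\vir}}D(J),\qquad
Z_X(D)=\sum_{n,\beta}\langle D\rangle^X_{n,\beta}\,q^nv^\beta,\qquad y=-q .
\]
Let $i:C\to X$ be a smooth connected curve of genus $g$ with normal bundle $N$. Set
\[
\delta=\deg N,\qquad c=c_1(X)\cdot C=\delta+2-2g .
\]
Let $p:Y\to X$ be the blowup along $C$, with exceptional divisor $j:E\to Y$ and projection $\pi:E\to C$. A class $\bh\in H_2(Y,\mathbb Z)$ is determined by $p_*\bh$ and $E\cdot\bh$. We write $p^!\beta$ for the class with $p_*p^!\beta=\beta$ and $E\cdot p^!\beta=0$. The problem is to compute $Z_Y$ from $Z_X$.

\paragraph{Earlier blowup formulae.}
Hu and Li \cite{HL} began the study of Donaldson--Thomas invariants under birational maps. They treated pulled-back classes for the blowup of a point, and certain flops. Ke \cite{Ke} compared stable pair invariants for particular classes and insertions, under positivity assumptions when the centre is a curve. Both use degeneration. Degeneration also gives reconstruction schemes that pass through relative invariants \cite{MP,PP}, but their coefficients are defined only by inverting matrices of further invariants. In Gromov--Witten theory, Iritani \cite{Iri} decomposed the quantum cohomology of an arbitrary blowup, and Lee and Yun \cite{LY} recently proved comparison results under positivity conditions.

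On surfaces, Nakajima and Yoshioka \cite{NY2,NY3} obtained blowup formulae by wall-crossing for perverse coherent sheaves, and Kuhn and Tanaka \cite{KT} extended them to virtual invariants of projective surfaces. Koseki \cite{Kos} constructed the corresponding moduli spaces for centres of codimension two in any dimension. To our knowledge, no explicit formula covering all classes and insertions on a threefold was known.

\paragraph{Two residue operators.}
Write $\chi(F,G)$ for the class of $R\Hom(F,G)$ taken along $C$. For a class $\xi$ of rank $r$, put $\Eu(\xi e^{\pm z})=\sum_k c_k(\xi)(\pm z)^{r-k}$. Let $\Res_z$ denote the coefficient of $z^{-1}$.

Let $A$ be a class of rank one on $B\times C$, and let $\Psi$ be a descendent polynomial on $C$. With $(x_1,\dots,x_m)\in C^m$ and $A_k=A-O_1-\dots-O_{k-1}$, define
\begin{align*}
\langle\Psi(T)\rangle^+_{A,m}&=\frac1{m!}\int_{C^m}\Res_{z_1}\cdots\Res_{z_m}
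\frac{\Psi(O_1+\dots+O_m)}{\prod_k\Eu\chi(A_k,O_k)},& O_k&=\cO_{x_k}e^{z_k},\\
\langle\Psi(T)\rangle^-_{A,m}&=\frac1{m!}\int_{C^m}\Res_{z_1}\cdots\Res_{z_m}
\frac{\Psi(O_1+\dots+O_m)}{\prod_k\Eu\chi(O_k,A_k)},& O_k&=\cO_{x_k}e^{-z_k}.
\end{align*}
The $k$-th factor is expanded in $z_k^{-1}$, and $\Res_{z_m}$ is taken first. Both expressions are descendent polynomials in $A$. The first lowers the complex degree by $m$ and the second raises it by $m$.

Now let $\Phi(J,Q)$ be a descendent polynomial in a rank one class $J$ on $X$ and a class $Q$ on $C$. With
\[
A=i^*J+Q\otimes\det N^\vee-Q\otimes K_X,
\]
we define
\begin{align*}
(\sS_0(u)\Phi)(J,Q)&=\sum_{m\ge0}(-u)^m\,\bigl\langle\Phi(J-i_*Q,\ Q\otimes K_X+T)\bigr\rangle^+_{A,m},\\
(\sS_1(u)\Phi)(J,Q)&=\sum_{m\ge0}u^{-m}\,\bigl\langle\Phi(J-i_*Q,\ Q\otimes K_X+A-T)\bigr\rangle^-_{A,m}.
\end{align*}

\paragraph{Main results.}
Fix $\rho\ge1$ and a partition $\lambda$ with at most $\rho$ parts. For $k\ge1-\rho$, put $\epsilon_k=1$ if $k$ is one of the numbers
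\[
k_r=\lambda_r-r+1\qquad(1\le r\le\rho),
\]
and $\epsilon_k=0$ otherwise. Define
\[
\sB_\lambda\Phi=\Bigl(\cdots\sS_{\epsilon_k}(y^kw)\cdots\sS_{\epsilon_{2-\rho}}(y^{2-\rho}w)\,\sS_{\epsilon_{1-\rho}}(y^{1-\rho}w)\,\Phi\Bigr)\Big|_{Q=0}.
\]
With $\mathrm n(\lambda)=\sum_r(r-1)\lambda_r$, and with $(r,s)$ denoting the box in row $r$ and column $s$, put
\[
\mathsf m_\lambda=y^{(2-2g)\mathrm n(\lambda)}\prod_{(r,s)\in\lambda}y^{1-g}\,(-y^{s-r}w)^{-c}\,v^{[C]}.
\]
Finally, for a descendent polynomial $D$ on $Y$, put
\begin{equation}\label{eq:F}
\begin{gathered}
\mathsf F(J,Q)=p^*J+j_*\bigl(\pi^*(i^*J-Q)\otimes\cO_E(E)\bigr),\\
D_\rho(J,Q)=D\bigl(\mathsf F(J,Q)\otimes\cO((\rho-1)E)\bigr).
\end{gathered}
\end{equation}

\begin{theorem}[Blowup formula]\label{th:main}
Fix $n$ and $\bh$. For all sufficiently large $\rho$ and every descendent polynomial $D$ on $Y$, the invariant $\langle D\rangle^Y_{n,\bh}$ is the coefficient of $q^n\,v^{p_*\bh}\,w^{-E\cdot\bh}$ in
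\[
\sum_\lambda \mathsf m_\lambda\,Z_X(\sB_\lambda D_\rho).
\]
Only finitely many terms contribute to this coefficient.
\end{theorem}

For insertions that vanish on $C$ the operators can be evaluated. Let $M(y)=\prod_{k\ge1}(1-y^k)^{-k}$, and write $h(\square)$ for the hook length of a box.

\begin{theorem}[Product formula]\label{th:product}
Suppose that $c\ge0$, and let $\gamma_1,\dots,\gamma_l\in H^{\ge3}(X,\mathbb Q)$, where $l\ge0$. Then
\[
\sum_{n,\beta}\Bigl\langle\prod_a\ch_{d_a}(p^*\gamma_a)\Bigr\rangle^Y_{n,p^!\beta}q^nv^\beta
=M(y)^{2-2g}\cdot U\cdot Z_X\Bigl(\prod_a\ch_{d_a}(\gamma_a)\Bigr).
\]
Here $U=1$ if $c>0$, while for $c=0$
\[
U=\sum_\lambda v^{|\lambda|[C]}\left(\frac{y^{|\lambda|+2\mathrm n(\lambda)}}{\prod_{\square\in\lambda}(1-y^{h(\square)})^2}\right)^{1-g}.
\]
\end{theorem}

The case $c>0$ is the analogue for ideal sheaves of a result of \cite{Ke}. The case $c=0$ covers every smooth curve in every Calabi--Yau threefold.

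\begin{theorem}[Birational threefolds]\label{th:birational}
Theorem \ref{th:main} can be solved recursively for the invariants of $X$ in terms of those of $Y$. If $X$ and $X'$ are birational smooth projective threefolds, then finitely many applications of the formula and its inverse express each descendent invariant of $X'$ as a finite linear combination of descendent invariants of $X$. In particular, all descendent invariants of rational threefolds are computed from those of $\mathbb P^3$.
\end{theorem}

\begin{remark}
Theorem \ref{th:product} can be compared with known results. The factor $M(y)^{2-2g}$ agrees with the degree zero series $M(-q)^{\int c_3-c_1c_2}$ \cite{MNOP,LP}. For $g=0$, Cauchy's identity gives $U=\prod_k(1-y^kv^{[C]})^{-k}$. This cancels the contribution of a $(-1,-1)$-curve, as it should. For $g=1$ we get $U=\prod_k(1-v^{k[C]})^{-1}$, the blowup factor for Euler characteristics of Hilbert schemes of points on a surface.
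\end{remark}

\paragraph{Strategy of the proof.}
\begin{enumerate}
\item \emph{Pass to nested ideals.} For large $\rho$, the scheme $I_n(Y,\bh)$ parametrizes pairs of ideals $J'\subset J$ on $X$ whose quotient is a sheaf of rank $\rho$ on $C$. The maps to the Hilbert schemes of $J$ and $J'$ need not be quasi-smooth, so there is no virtual pushforward formula along either of them.
\item \emph{Compare the two projections.} Over a fixed ideal $J$, the pairs $J'\subset J$ and the pairs $J\subset J''$ are the two extreme chambers of one wall-crossing problem. Crossing it moves an integral one step up a chain of ideals. Such chains become stationary, and then the integral lives on a Hilbert scheme of $X$.
\item \emph{Evaluate the wall terms on a test family.} The walls involve semistable sheaves of all ranks on $C$. We show that their total contribution depends only on one class $A$ of rank one. It can therefore be computed when $A$ is a sheaf, where it is an integral over subsheaves of $A$. These have rank one or zero, which gives $\sS_0$ and $\sS_1$.
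\end{enumerate}
The master space is that of Thaddeus \cite{Tha}. To reduce to one-dimensional stabilizers we use the auxiliary stability conditions, and the insertion of the Euler class of a flag bundle, from \cite{NY3} and \cite[\S\S4.2, 6.1]{KT}. This technique goes back to Mochizuki \cite{Moc} and is developed in general by Joyce \cite{Joy}. Determining a universal expression on test families follows \cite{EGL}.

\paragraph{Structure of this paper.}
Section \ref{sec:background} lists the results that we quote and treats the test families. Sections \ref{sec:nested} and \ref{sec:master} carry out the three steps above. The theorems are proved in Section \ref{sec:proofs}.

\subsection*{Conventions}
We work over $\mathbb C$, with rational (co)homology. Functors applied to complexes or $K$-theory classes are derived. Families of sheaves are flat, and injectivity or surjectivity of a family of maps is meant fibrewise. Properness and good moduli spaces of derived stacks refer to their classical truncations.

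The symbol $\ch_k(\gamma)$ on $Z$ has degree $k+\frac12\deg\gamma-\dim Z$. Symbols of negative degree vanish, and those of degree zero are numbers once the topological type is fixed. By Grothendieck--Riemann--Roch and the K\"unneth formula, all substitutions used here are formal operations on descendent polynomials. We have
\begin{equation}\label{eq:selfint}
\ch(i^*i_*Q)=\ch(Q)\,\ch(\cO_C-N^\vee+\det N^\vee)=0,
\end{equation}
because the second factor lies in $H^{\ge4}(C)$.

\section{Background}\label{sec:background}

\subsection{Virtual classes and good moduli spaces}
We use the following results.
\begin{itemize}
\item[(V1)] A quasi-smooth derived algebraic space has a virtual class \cite{BF,STV}. On a projective scheme this class depends only on the scheme and on the $K$-theory class of the tangent complex \cite[Theorem 4.6]{Sie}.
\item[(V2)] Let $B$ be quasi-smooth and projective, and let $\mathbb E$ be perfect of amplitude $[0,1]$. Let $P$ be the derived scheme of lines in $H^0(\mathbb E)$, with hyperplane class $h$. For every polynomial $f$,
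\[
\pr_*\bigl(f(h)\cap[P]^\vir\bigr)=\Res_z\frac{f(z)}{\Eu(\mathbb Ee^z)}\cap[B]^\vir .
\]
This follows by writing $\mathbb E=[E^0\to E^1]$ and $P$ as a zero locus in $\mathbb P(E^0)$.
\item[(V3)] For a $\mathbb C^*$-action on a quasi-smooth space, the virtual class is the sum over the fixed components of their virtual classes divided by the Euler classes of their virtual normal bundles \cite{GP,AKLPR}.
\item[(G1)] A stack of finite type with affine diagonal has a separated good moduli space if and only if it is $\Theta$-reductive and S-complete. The stack $\Coh(C)$ has these two properties, and they pass to stacks affine over $B\times\Coh(C)$ for a separated scheme $B$ \cite{AHH}.
\item[(G2)] Let $\mathcal X'\to\mathcal X$ be projective, where $\mathcal X$ has affine diagonal and a good moduli space $\overline X$. The semistable locus of a relatively ample rational line bundle is given by the Hilbert--Mumford criterion, and it has a good moduli space that is proper over $\overline X$. Indeed, \'etale locally on $\overline X$ the stack $\mathcal X$ is the quotient of an affine scheme by a reductive group \cite{AHR}, so this is classical geometric invariant theory.
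\end{itemize}

\subsection{Quot schemes of a rank one sheaf}

\begin{lemma}\label{lem:quot}
Let $A$ be a family of rank one coherent sheaves on $C$ over a quasi-smooth projective $B$. Let $\mathcal Q^+_m$ and $\mathcal Q^-_m$ be the derived schemes of quotients, respectively subsheaves, $T$ of $A$ of length $m$. Then
\[
\pr_*\bigl(\Psi(T)\cap[\mathcal Q^\pm_m]^\vir\bigr)=\langle\Psi(T)\rangle^\pm_{A,m}\cap[B]^\vir .
\]
\end{lemma}
\begin{proof}
Let $W$ parametrize successive quotients $A\to T\to T_1$ with $T_1$ of length one. It is the scheme of lines for $\chi(T,\cO_x)=T_x^\vee$ over $\mathcal Q^+_m\times C$. By (V2), its virtual class pushes forward to $[\mathcal Q_m^+]^\vir$ multiplied by $\int_Cc_1(T_x)=m$.

On the other hand, $W$ is $\mathcal Q^+_{m-1}$ for the family $\ker(A\to T_1)$ over the scheme of lines for $\chi(A,\cO_x)$. There $T_1=\cO_xe^h$. Induction on $m$ and (V2) give the formula.

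For $\mathcal Q^-_m$ use flags $T_1\subset T\subset A$. Now $T_1=\cO_xe^{-h}$ and $\chi(\cO_x,T)=-T_x\otimes T_{C,x}$, and the multiplicity is again $m$.
\end{proof}

\begin{lemma}\label{lem:test}
Given integers $d$ and $e$, there is a family $A$ of sheaves of rank one and degree $d$ over a smooth projective variety, whose descendents of positive degree satisfy no relations in degrees $\le e$ other than linearity and graded commutativity.
\end{lemma}
\begin{proof}
Over $(C\times\mathbb P^m)^m$ take $A=L_0\oplus\bigoplus_l\cO_{x_l}e^{h_l}$. Here $L_0$ is a fixed line bundle of degree $d-m$, and the $h_l$ are the hyperplane classes. The descendents of positive degree are related by an invertible triangular linear map to the power sums
\[
\sum_l\gamma(x_l)h_l^k,\qquad (k,\gamma)\ne(0,1),
\]
where $\gamma$ runs through a basis of $H^*(C)$. In a product of $r\le m$ power sums, the part involving $r$ distinct indices is the symmetrization of the corresponding tensor. For $m\gg e$ these leading parts are linearly independent in degrees $\le e$.
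\end{proof}

\section{Nested ideals and their moduli spaces}\label{sec:nested}

\subsection{Factorizations}
Let $\cP$ be the derived stack of maps $\varphi:F_1\to F_0$ of coherent sheaves on $C$. It is the total space of $R\Hom(F_1,F_0)$ over the smooth stack $\Coh(C)^2$, so it is quasi-smooth.

\begin{definition}
A family $\varphi:F_1\to F_0$ of constant topological type over a projective derived scheme $B$ is \emph{admissible} if $B\to\cP$ is quasi-smooth. For a class $\kappa=(\text{rank},\text{degree})$, let $\cT_\kappa\to B$ be the derived stack of factorizations
\[
F_1\xrightarrow{\ \varphi_1\ }K\xrightarrow{\ \varphi_0\ }F_0
\]
of $\varphi$ through a coherent sheaf $K$ of class $\kappa$.
\end{definition}

The stack of all chains $F_1\to K\to F_0$ is the total space of $R\Hom(F_1,K)\oplus R\Hom(K,F_0)$ over $\Coh(C)^3$. It is quasi-smooth, and $\cT_\kappa$ is its base change along $B\to\cP$. For an admissible family, $\cT_\kappa$ is therefore quasi-smooth, and in $K$-theory
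\begin{equation}\label{eq:tangent}
T_{\cT_\kappa}=T_B+\chi(K-F_1,\ F_0-K).
\end{equation}
Let $\cT^\inj_\kappa$ be the open substack where $\varphi_0$ is injective, and $\cT^\sur_\kappa$ the one where $\varphi_1$ is surjective. Their truncations are closed in relative Quot schemes of $F_0$ and $F_1$, so they are projective schemes.

\subsection{Nested ideals}
Let $\cN(\beta,n;\rho,d)$ be the scheme of pairs of ideals $J'\subset J$ such that $J\in I_n(X,\beta)$ and $J/J'=i_*Q$, where $Q$ is a sheaf of rank $\rho$ and degree $d$ on $C$. Thus $\cN(\beta,n;0,0)=I_n(X,\beta)$.

Let $B$ be $I_n(X,\beta)$ with its derived structure as a moduli space of torsion-free sheaves with trivialized determinant. Its tangent complex is $R\Hom(J,J)_0[1]$. For $k\gg0$ put $F_0=\pr_{B*}J(k)\boxtimes\cO_C(-k)$, and complete the evaluation map to a triangle
\[
F_1\xrightarrow{\ \varphi\ }F_0\to Li^*J .
\]
By the Koszul resolution, $\mathrm{Tor}_2(J,\cO_C)$ is locally the submodule of $J$ annihilated by $I_C$, which is zero. So each fibre of $Li^*J$ has cohomology only in degrees $-1$ and $0$, and $F_1$ is a flat family of sheaves. The class $F_0-F_1$ has rank one and degree zero.

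\begin{lemma}\label{lem:admissible}
This family is admissible.
\end{lemma}
\begin{proof}
The map $\cP\to\Perf(C)$ given by the cone has relative tangent complex $R\Hom(F_0,F_1)[1]$, so it is smooth. It is thus enough to show that $B\to\Perf(C)$ is quasi-smooth. We have $\Ext^3(J,J)_0=0$ and $\Ext^{\ge3}_C(Li^*J,Li^*J)=0$. It remains to prove that
\[
\Ext^2_X(J,J)_0\to\Ext^2_C(Li^*J,Li^*J)=\Ext^2_X(J,J\otimes^L\cO_C)
\]
is surjective. The summand $H^2(\cO_X)$ of $\Ext^2(J,J)$ maps through $H^2(\cO_C)=0$, so we may drop the trace-free condition. The cokernel is then the kernel of
\[
\Ext^3(J,J\otimes^LI_C)\to\Ext^3(J,J).
\]
This map is Serre dual to $\Hom(J,J\otimes K_X)\to\Hom(J\otimes I_C,J\otimes K_X)$. A map to a torsion-free sheaf is determined outside codimension two. Hence both groups are $H^0(K_X)$, and the map is an isomorphism.
\end{proof}

\begin{proposition}\label{prop:nested}
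For this family:
\begin{enumerate}
\item $\cT^\inj$ is the scheme of nested pairs whose larger ideal lies in $B$, with $Q=F_0/K$.
\item $\cT^\sur$ is the scheme of nested pairs whose smaller ideal lies in $B$, with $Q=\ker\varphi_1\otimes\det N$.
\item The two virtual classes obtained in this way on each $\cN(\beta,n;\rho,d)$ agree.
\end{enumerate}
\end{proposition}
\begin{proof}
Part 1 holds because $\coker\varphi=J\otimes\cO_C$.

For part 2, call the given ideal $J'$ and put $G=\ker\varphi_1$. A map $G\to F_1$ killed by $\varphi$ is the same as an element of
\[
\Hom(G,Li^*J'[-1])=\Ext^1(i_*Q,J'),\qquad Q=G\otimes\det N.
\]
Here we used $i^!=Li^*\otimes\det N[-2]$, and the identification holds in families. We obtain an extension $0\to J'\to J\to i_*Q\to0$. On a fibre, $J$ has torsion exactly when the extension splits over a nonzero subsheaf of $Q$. This happens exactly when $G\to F_1$ is not injective. Since $C$ has codimension two, $\det J=\det J'$, so a torsion-free $J$ is an ideal containing $J'$.

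For part 3, write $\chi_X$ for $R\Hom$ along $X$. By \eqref{eq:tangent}, the two tangent classes are
\begin{gather*}
\chi_X(\cO,\cO)-\chi_X(J,J)+\chi(i^*J-Q,Q),\\
\chi_X(\cO,\cO)-\chi_X(J',J')-\chi(G,i^*J'+G).
\end{gather*}
We have $\chi(i^*J,Q)=\chi_X(J,i_*Q)$ and $\chi(G,i^*J')=\chi_X(i_*Q,J')$. So both classes equal
\begin{equation}\label{eq:nestedtangent}
\chi_X(\cO,\cO)-\chi_X(J,J')-\chi(Q,Q),
\end{equation}
and (V1) applies.
\end{proof}

\subsection{The Hilbert scheme of the blowup}
The next result is a form of the comparison of $m$-stability with ordinary stability for large $m$; compare \cite{NY2,Kos}.

\begin{proposition}\label{prop:blowup}
Fix $n$ and $\bh$. For $\rho\gg0$, the rule
\[
I\longmapsto\bigl(p_*I(-\rho E)\subset p_*I(-(\rho-1)E)\bigr)
\]
is an isomorphism from $I_n(Y,\bh)$ to $\cN(\beta_\rho,n_\rho;\rho,d_\rho)$, where
\begin{gather*}
\beta_\rho=p_*\bh+\tbinom\rho2[C],\qquad d_\rho=-\tbinom\rho2\delta-E\cdot\bh,\\
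n_\rho=n-(\rho-1)E\cdot\bh+\tbinom\rho2(1-g)-\tbinom\rho3\delta .
\end{gather*}
It preserves virtual classes and identifies $D(I)$ with $D_\rho(J,Q)$.
\end{proposition}

\begin{proof}
\emph{An equivalence.} Let $\mathcal D$ be the category of triples $(J,Q,Li^*J\to Q)$ with $J\in\Perf(X)$ and $Q\in\Perf(C)$. Define
\[
\Xi:\Perf(Y)\to\mathcal D,\qquad F\mapsto(Rp_*F,\ R\pi_*Lj^*F).
\]
The fibre of $J\to i_*Q$ is then $Rp_*F(-E)$. Put $\iota V=j_*(\pi^*V\otimes\cO_E(E))$. By Orlov's theorem \cite{Orl}, the functors $Lp^*$ and $\iota$ are fully faithful and their images generate $\Perf(Y)$. The two components of $\Xi$ are the right adjoints of $Lp^*$ and $\iota[-1]$. Moreover
\[
\Xi(Lp^*J)=(J,Li^*J),\qquad \Xi(\iota V)=(0,V[1]).
\]
By adjunction, $\Xi$ is bijective on morphisms out of these generators, and their images generate $\mathcal D$. So $\Xi$ is an equivalence, and the same holds over any base scheme. The class of $\Xi^{-1}(J,Q)$ is $\mathsf F(J,Q)$, and
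\begin{equation}\label{eq:chiY}
\chi_Y(F,F)=\chi_X(J,J)+\chi(Q,Q)-\chi(i^*J,Q).
\end{equation}

By relative Serre vanishing, $\Xi(I(-(\rho-1)E))$ is a family of nested ideals for $\rho\gg0$. Its invariants are computed from $Rp_*\cO(-kE)=I_C^k$ and $I_C^k/I_C^{k+1}=\mathrm{Sym}^kN^\vee$.

Conversely, take a point of $\cN(\beta_\rho,n_\rho;\rho,d_\rho)$ and put $F=\Xi^{-1}(J,Q)\otimes\cO((\rho-1)E)$. We show that $F$ is a torsion-free sheaf once $\rho$ exceeds a bound depending only on $n$ and $\bh$.

\emph{$F$ is a sheaf.} The complexes $Rp_*F(-kE)$ are torsion-free sheaves for $k=\rho-1$ and $k=\rho$. The fibres of $p$ have dimension at most one, so $p_*$ and $R^1p_*$ of the cohomology sheaves of $F(-kE)$ are subquotients of the cohomology of $Rp_*F(-kE)$. Let $H=\mathcal H^a(F)$ with $a\neq0$. The only term that could be nonzero is $R^1p_*H(-kE)$ for $a=-1$. It is supported on $C$ and is a subsheaf of a torsion-free sheaf, so it vanishes too. Hence $\Xi(H(-(\rho-1)E))=0$, and $H=0$.

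Let $T\subset F$ be the torsion subsheaf. It is supported on $E$, and $p_*T(-\rho E)=0$. If $r$ is its length at the generic point of $E$, then $F/T=I_Z(-rE)$ for a subscheme $Z$ of dimension at most one.

\emph{We have $r=0$.} Write $\ch_2(Rp_*T)=a[C]$. Over the generic point of $C$, twisting by $\cO(-E)$ increases $a$ by $r$. So $p_*T(-\rho E)=0$ gives $a\le-\rho r$. Computing $\ch_2(Rp_*F)$ gives
\[
p_*\bh=\bigl(\tbinom{r+1}2-a\bigr)[C]+p_*[Z].
\]
Fix a polarization of $X$ and an integer $k\ge0$ with $k\deg C\ge\deg p_*\bh$. For $\rho>k$ the last equation forces $r=0$.

\emph{We have $T=0$.} Suppose not. Now $\dim T\le1$ and $p_*T(-\rho E)=0$. So $T$ has class $tf$, where $f$ is a fibre of $\pi$ and $t\ge1$, and its Euler characteristic is at most $-\rho t$. Hence $[Z]=\bh+tf$ and
\begin{equation}\label{eq:upper}
\chi\bigl(Y,\cO_Z(-kE)\bigr)\le n-kE\cdot\bh-(\rho-k)t .
\end{equation}
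We bound the left side from below. Let $R$ be the local ring of $X$ at the generic point of $C$. Over $R$, the scheme $Z$ is a subscheme of $\mathbb P^1_R$ of length at most $k$, so forms of degree $k$ surject onto $\cO_Z(k)$. Thus the cokernel of $I_C^k\to p_*\cO_Z(-kE)$ is zero-dimensional. Also $R^1p_*\cO_Z(-kE)=0$, as it is a quotient of $R^1p_*\cO(-kE)$.

So the left side of \eqref{eq:upper} is at least the Euler characteristic of a quotient of $I_C^k$ of dimension at most one and class $p_*\bh$. Such a quotient is filtered by a bounded number of fixed twists of structure sheaves of subschemes of bounded degree. The bound on the arithmetic genus of curves of given degree now gives a lower bound that is independent of $Z$. This contradicts \eqref{eq:upper} for large $\rho$.

\emph{Conclusion.} Applying $\Xi^{-1}$ to the universal nested pair and twisting gives a flat family of torsion-free sheaves with trivialized determinant. This defines the inverse morphism. By \eqref{eq:chiY}, the tangent class of $I_n(Y,\bh)$ is \eqref{eq:nestedtangent}, so the virtual classes agree by (V1).
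\end{proof}

\section{Master space for wall-crossing}\label{sec:master}

Fix an admissible family $\varphi:F_1\to F_0$ over $B$. The aim of this section is the following identity in $H_*(B)$.

\begin{theorem}\label{th:transfer}
Assume that $\rk F_0-\rk F_1=1$. On $\cT^\sur_{\kappa'}$ put
\[
G=\ker\varphi_1,\qquad A=F_0-F_1+G-G\otimes\omega_C .
\]
For every descendent polynomial $\Phi$ on $C$,
\[
\pr_*\bigl(\Phi(F_0-K)\cap[\cT^\inj_\kappa]^\vir\bigr)
=\sum_{\kappa'}(-1)^{\rk\chi(G,\kappa-\kappa')}\,\pr_*\bigl(\Phi_{\kappa'}\cap[\cT^\sur_{\kappa'}]^\vir\bigr).
\]
The sum is finite, and
\[
\Phi_{\kappa'}=\begin{cases}
\langle\Phi(G\otimes\omega_C+T)\rangle^+_{A,m}&\text{if }\kappa-\kappa'=(1,\deg A-m),\ m\ge0,\\
\langle\Phi(G\otimes\omega_C+A-T)\rangle^-_{A,m}&\text{if }\kappa-\kappa'=(0,m),\ m\ge0,\\
0&\text{otherwise.}
\end{cases}
\]
\end{theorem}

\subsection{Stack of semistable factorizations}
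For $\tau\in\mathbb Q$ put $\theta=\deg-\tau\rk$, and for $\tau=\infty$ put $\theta=-\rk$. Let $\cS_\tau$ be the abelian category of semistable sheaves of slope $\tau$. For $\tau=\infty$ these are the torsion sheaves.

\begin{definition}
A factorization is \emph{$\tau$-semistable} if $\theta\le0$ on all subsheaves of $\ker\varphi_0$ and $\theta\ge0$ on all quotients of $\coker\varphi_1$. These factorizations form $\cT^\tau_\kappa$. In $\cT^{\tau+}_\kappa$ we also require that $\coker\varphi_1$ has no nonzero quotient in $\cS_\tau$. In $\cT^{\tau-}_\kappa$ we instead require that $\ker\varphi_0$ has no nonzero subsheaf in $\cS_\tau$.
\end{definition}

These conditions are open, by properness of Quot schemes. By definition $\cT^{\infty+}_\kappa=\cT^\sur_\kappa$.

\begin{lemma}\label{lem:bounded}
The stack $\cT^\tau_\kappa$ is of finite type, and it equals $\cT^\inj_\kappa$ for $\tau\ll0$. It changes only at finitely many critical values of $\tau$, among which we count $\infty$. For consecutive critical values $\tau>\tau'$ we have $\cT^{\tau-}_\kappa=\cT^{\tau'+}_\kappa$.
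\end{lemma}
\begin{proof}
A $\tau$-semistable factorization satisfies
\begin{equation}\label{eq:mumin}
\mu_{\min}(K)\ge\min\bigl(\tau,\mu_{\min}(F_1)\bigr).
\end{equation}
So the factorizations that are semistable for some $\tau\ge\tau_0$ form a bounded family. The sheaves $\ker\varphi_0$ and $\coker\varphi_1$ then have only finitely many Harder--Narasimhan slopes, and these include all critical values $\ge\tau_0$.

If $\tau<0$ and $\ker\varphi_0\ne0$, then the image of $\varphi_0$ has degree at least $\deg K-\tau$. For $\tau\ll0$ this is impossible for a subsheaf of $F_0$. Conversely $\cT^\inj_\kappa$ is bounded, so all its points are $\tau$-semistable for $\tau\ll0$.
\end{proof}

\begin{lemma}\label{lem:gms}
The stack $\cT^\tau_\kappa$ has a separated good moduli space $\overline T{}^\tau_\kappa$.
\end{lemma}
\begin{proof}
A filtration of a point of $\cT_\kappa$ is a decreasing $\mathbb Z$-filtration of $K$ with $\operatorname{im}\varphi_1\subset K_0$ and $K_1\subset\ker\varphi_0$. Define its weight by
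\begin{equation}\label{eq:weight}
\sum_k k\,\theta(K_k/K_{k+1})=\sum_{k\ge1}\theta(K_k)-\sum_{k\le0}\theta(K/K_k).
\end{equation}
For a semistable point the weight is at most zero. If it is zero, then every term on the right vanishes. The graded pieces with $k\ne0$ then lie in $\cS_\tau$, and the piece with $k=0$ is a semistable factorization. So the associated graded object is semistable.

The truncation of $\cT_\kappa$ is affine over $B\times\Coh(C)$, so it is $\Theta$-reductive and S-complete. We must check that the point added in either extension problem is semistable. For S-completeness, it is the common associated graded of two opposite filtrations of semistable points. Their weights are opposite and nonpositive, hence zero. For $\Theta$-reductivity, it is the associated graded of a filtration of a semistable point that is a limit of filtrations of weight zero. So (G1) applies.
\end{proof}

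\subsection{Subspaces of sections}
Fix $\tau_0$ and a line bundle $L$ on $C$ such that $\deg L+\min(\tau_0,\mu_{\min}(F_1))>2g$ on all fibres. Put
\[
\Gamma(K)=H^0(K\otimes L),\qquad \nu(K)=\dim\Gamma(K).
\]
Let $\tau\ge\tau_0$. By \eqref{eq:mumin}, $H^1(K\otimes L)=0$ for $\tau$-semistable factorizations of every class. The same holds for $S\in\cS_\tau$, and $\nu(S)>0$ if $S\ne0$.

Let $\cG^\ell_\kappa$ be the open substack of the Grassmann bundle of $\ell$-dimensional subspaces $V\subset\Gamma(K)$ over $\cT^\tau_\kappa$ defined by the following conditions.
\begin{itemize}
\item[(S)] $V\cap\Gamma(S)=0$ for every subsheaf $S\in\cS_\tau$ of $\ker\varphi_0$.
\item[(T)] $V\to\Gamma(S)$ is nonzero for every nonzero quotient $S\in\cS_\tau$ of $\coker\varphi_1$.
\end{itemize}
Then $\cG^0_\kappa=\cT^{\tau+}_\kappa$ and $\cG^{\nu(\kappa)}_\kappa=\cT^{\tau-}_\kappa$.

\begin{lemma}\label{lem:proper}
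Both $\overline T{}^\tau_\kappa$ and $\cG^\ell_\kappa$ are proper algebraic spaces.
\end{lemma}
\begin{proof}
Choose a rational $\varepsilon>0$ with $\varepsilon\nu(\kappa)<1$. For a subquotient $S$ of $K$, let $V_S\subset\Gamma(S)$ be the induced subspace. The Hilbert--Mumford weight of $(\det V)^{-1}\otimes(\det\Gamma(K))^\varepsilon$ is given by \eqref{eq:weight} with $\theta(S)$ replaced by $\dim V_S-\varepsilon\nu(S)$. So its semistable locus is $\cG^\ell_\kappa$, and no point is strictly semistable. The stabilizers are therefore finite. They are also open subsets of affine spaces of endomorphisms, so they are trivial. By (G2), $\cG^\ell_\kappa$ is an algebraic space proper over $\overline T{}^\tau_\kappa$.

We prove that $\overline T{}^\tau_\kappa$ is proper by induction on $\rk\kappa$, and for fixed $\kappa$ by descending induction on the critical values. Take the maximal quotient $S\in\cS_\tau$ of $\coker\varphi_1$. This degenerates a semistable factorization to $K'\oplus S$ with $K'\in\cT^{\tau+}_{\kappa'}$. So $\overline T{}^\tau_\kappa$ is covered by the images of finitely many products of some $\cT^{\tau+}_{\kappa'}$ with a projective moduli space of semistable sheaves.

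Each first factor is proper. If $\tau=\infty$, it is $\cT^\sur_{\kappa'}$. If $\tau<\infty$ and $S\ne0$, then $\rk\kappa'<\rk\kappa$. If $\tau<\infty$ and $S=0$, it is $\cT^{\tau'-}_\kappa$ for the preceding critical value $\tau'$. A separated space of finite type that is covered by the images of finitely many proper spaces is proper.
\end{proof}

\subsection{Construction of the master space}
For a nonzero class $\sigma$ of slope $\tau$, let $P_\sigma$ be the moduli space of pairs consisting of $S\in\cS_\tau$ of class $\sigma$ and a line $\Lambda\subset\Gamma(S)$ that lies in $\Gamma(S')$ for no proper subobject $S'\in\cS_\tau$. It is smooth, and it is proper by (G2). We normalize its universal sheaf so that $\Lambda$ is trivial. For a descendent polynomial $\Psi$ with coefficients in $H^*(B)$, define
\begin{equation}\label{eq:R}
(R_\sigma\Psi)(K)=-\int_{P_\sigma}\Res_z\frac{\Eu(\Gamma(S)/\Lambda)\cdot\Psi(K+Se^z)}
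{\Eu\chi(F_1-K,Se^z)\cdot\Eu\chi(Se^z,F_0-K)} .
\end{equation}
Here $\Eu(\Gamma(S)/\Lambda)$ is the ordinary Euler class. With $T_{\mathrm{Gr}}$ the relative tangent bundle of the Grassmann bundle, put
\[
I^\ell_\kappa(\Psi)=\pr_*\bigl(\Psi(K)\Eu(T_{\mathrm{Gr}})\cap[\cG^\ell_\kappa]^\vir\bigr)\in H_*(B).
\]

\begin{proposition}\label{prop:onestep}
For $0\le\ell<\nu(\kappa)$,
\[
(\ell+1)\,I^{\ell+1}_\kappa-(\nu(\kappa)-\ell)\,I^\ell_\kappa=\sum_{\mu(\sigma)=\tau}I^\ell_{\kappa-\sigma}\circ R_\sigma .
\]
\end{proposition}
\begin{proof}
Consider the bundle of flags $V\subset V'\subset\Gamma(K)$ of dimensions $\ell$ and $\ell+1$ over $\cT^\tau_\kappa$. For rational $0<s<1$, let $\mathcal X_s$ be the semistable locus of
\[
(\det V)^{s-1}\otimes(\det V')^{-s}\otimes(\det\Gamma(K))^\varepsilon.
\]
Put
\[
\vartheta_s(S)=(1-s)\dim V_S+s\dim V'_S-\varepsilon\nu(S).
\]
Semistability means that $\vartheta_s\le0$ on subsheaves of $\ker\varphi_0$ in $\cS_\tau$, and $\vartheta_s\ge0$ on quotients of $\coker\varphi_1$ in $\cS_\tau$.

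For $s$ near $0$, the space $\mathcal X_s$ is the $\mathbb P^{\nu(\kappa)-\ell-1}$-bundle over $\cG^\ell_\kappa$. For $s$ near $1$, it is the $\mathbb P^\ell$-bundle over $\cG^{\ell+1}_\kappa$. Let $\alpha=\Psi(K)\Eu(T_{\mathrm{Fl}})$, where $T_{\mathrm{Fl}}$ is the relative tangent bundle of the flag bundle. The left side of the proposition is the change of $\pr_*(\alpha\cap[\mathcal X_s]^\vir)$ between these two chambers.

\emph{The walls.} For $S\neq0$, the equation $\vartheta_s(S)=0$ forces $V_S=0$, $\dim V'_S=1$ and $s=\varepsilon\nu(S)$. Since $V'/V$ is a line, a graded object has at most one such summand. The polystable points that are not stable are therefore the sums
\[
K=K'\oplus S,\qquad V\subset\Gamma(K'),\qquad V'=V\oplus\Lambda,
\]
where $(K',V)\in\cG^\ell_{\kappa-\sigma}$, $(S,\Lambda)\in P_\sigma$ and $s=\varepsilon\nu(\sigma)$. Their stabilizer is the $\mathbb C^*$ that scales $S$. It acts on $V'/V$ with weight one.

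\emph{The master space.} Fix such an $s$, with neighbouring chambers $s_-<s<s_+$. Let $\mathcal Z$ be the semistable locus in $\mathbb P(\cO\oplus V'/V)\to\mathcal X_s$ for $\cO(1)\otimes(V'/V)^{1/2}$. At the points just described, the two sections have weights $\pm\frac12$. So all semistable points have trivial stabilizer. By (G2) and Lemma \ref{lem:proper}, $\mathcal Z$ is a proper quasi-smooth algebraic space.

Let $\mathbb C^*$ act by scaling one summand. The fixed locus consists of $\mathcal X_{s_-}$ and $\mathcal X_{s_+}$, whose normal bundles are lines of opposite weights $\pm1$, and of the products $\cG^\ell_{\kappa-\sigma}\times P_\sigma$. Along such a product, the derived fixed locus parametrizes graded objects, so it is the derived product. There $K=K'+Se^z$. By \eqref{eq:tangent}, the virtual normal bundle is
\[
\chi(F_1-K',Se^z)+\chi(Se^z,F_0-K')+T_{\mathrm{Fl}}^{\mathrm{mov}} .
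\]
The Euler class of the last term cancels against the moving part of $\Eu(T_{\mathrm{Fl}})$ in $\alpha$. The fixed part of $T_{\mathrm{Fl}}$ is $T_{\mathrm{Gr}}\oplus\Gamma(S)/\Lambda$.

The class $\pr_*(\alpha\cap[\mathcal Z]^\vir)$ is a polynomial in $z$, so its residue vanishes. By (V3), the change from $s_-$ to $s_+$ is the sum of $I^\ell_{\kappa-\sigma}(R_\sigma\Psi)$ over the $\sigma$ with $\varepsilon\nu(\sigma)=s$. Summing over the walls finishes the proof.
\end{proof}

\subsection{Summation of the wall terms}
Write $I^\inj_\kappa(\Psi)$ and $I^\sur_\kappa(\Psi)$ for the pushforwards of $\Psi(K)$ capped with the virtual classes of $\cT^\inj_\kappa$ and $\cT^\sur_\kappa$.

\begin{proposition}\label{prop:sum}
If $\tau_0$ lies below all critical values of $\kappa$, then
\[
I^\inj_\kappa=\sum_{\substack{r\ge0\\ \mu(\sigma_1)\ge\dots\ge\mu(\sigma_r)\ge\tau_0}}
\mathsf c(\sigma_1,\dots,\sigma_r)\; I^\sur_{\kappa-\sigma_1-\dots-\sigma_r}\circ R_{\sigma_1}\circ\dots\circ R_{\sigma_r}.
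\]
The rational numbers $\mathsf c(\sigma_1,\dots,\sigma_r)$ depend on $L$, but not on $\kappa$ or on the family.
\end{proposition}
\begin{proof}
For fixed $\tau$, put $I_\kappa(t)=\sum_\ell t^\ell(1-t)^{\nu(\kappa)-\ell}I^\ell_\kappa$. Its values at $t=0$ and $t=1$ are the functionals for $\cT^{\tau+}_\kappa$ and $\cT^{\tau-}_\kappa$. Since $\nu$ is additive, Proposition \ref{prop:onestep} says that
\[
\frac{d}{dt}I_\kappa(t)=\sum_{\mu(\sigma)=\tau}(1-t)^{\nu(\sigma)-1}\,I_{\kappa-\sigma}(t)\circ R_\sigma .
\]
Repeated integration gives a formula of the stated shape for one wall, with coefficients
\[
\int_{0<t_1<\dots<t_r<1}\prod_k(1-t_k)^{\nu(\sigma_k)-1}\,dt_k .
\]
Now compose these formulae for all walls, using Lemma \ref{lem:bounded}. By \eqref{eq:mumin} and the bound $\mu(\sigma_k)\ge\tau_0$, only finitely many classes and walls occur.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:transfer}]
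\emph{Dependence on one class.} Evaluate $R_{\sigma_1}\cdots R_{\sigma_r}\Psi$ on the universal sheaf $K'$ of $\cT^\sur_{\kappa'}$. Write $S_k$ for the universal sheaf on $P_{\sigma_k}$ twisted by $e^{z_k}$. By \eqref{eq:R}, the result is an iterated residue and integral of $\Psi(K'+\sum_kS_k)$. Its $k$-th denominator is the Euler class of
\[
\chi(G,S_k)+\chi(S_k,F_0-K')-\sum_{l<k}\bigl(\chi(S_l,S_k)+\chi(S_k,S_l)\bigr).
\]
Serre duality gives $\chi(G,S_k)=-\chi(S_k,G\otimes\omega_C)^\vee$. Dualizing a class multiplies its Euler class by $(-1)^{\rk}$. Since $F_0-K'-G\otimes\omega_C=A$, the first two terms contribute
\[
(-1)^{\rk\chi(G,\sigma_k)}\Eu\chi(S_k,A).
\]
Collect the terms of Proposition \ref{prop:sum} with $\sum_k\sigma_k=\kappa''$. We obtain
\begin{equation}\label{eq:W}
I^\inj_\kappa(\Psi)=\sum_{\kappa'+\kappa''=\kappa}(-1)^{\rk\chi(G,\kappa'')}\,
\pr_*\Bigl(W_{\kappa''}\bigl(A;\Psi(K'+\,\cdot\,)\bigr)\cap[\cT^\sur_{\kappa'}]^\vir\Bigr).
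\end{equation}
Here $W_{\kappa''}(A;\Psi)$ is a descendent polynomial in $A$. It is linear in $\Psi$, and otherwise it depends only on $\kappa''$, $\tau_0$ and $L$.

\emph{Finiteness.} A count of degrees in \eqref{eq:R} shows that $W_{\kappa''}$ lowers the degree by $\rk\chi(\kappa'',A-\kappa'')$. As $A$ has rank one, this number is $-\deg\kappa''$ plus a constant depending only on the ranks of $\kappa'$ and $\kappa''$. So $\deg\kappa''$ is bounded below in the nonzero terms. It is bounded above because $K'$ is a quotient of $F_1$. Hence a finite set of classes $\kappa''$ contributes. Neither this set nor the degrees of the polynomials that occur depend on $\tau_0$ or $L$.

\emph{Evaluation.} For each of these classes, choose a family $A$ as in Lemma \ref{lem:test}, of the required degree and with no relations in the degrees that occur. The family $0\to A$ is admissible, because its base and $\Coh(C)$ are smooth. Now choose $\tau_0$ below the critical values of the given problem and of these finitely many test problems. Then choose one $L$ for all of them.

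For $0\to A$, the space $\cT^\sur_{\kappa'}$ is the base if $\kappa'=0$ and is empty otherwise. So \eqref{eq:W} shows that $W_{\kappa''}(A;\Psi)$ is the virtual pushforward of $\Psi(K)$ from the scheme of subsheaves $K\subset A$ of class $\kappa''$. This scheme is empty unless $K$ has finite colength or finite length $m$. In these two cases, Lemma \ref{lem:quot} evaluates the pushforward as $\langle\Psi(A-T)\rangle^+_{A,m}$ and $\langle\Psi(T)\rangle^-_{A,m}$. By the choice of the test families, these are identities of descendent polynomials.

Substitute them into \eqref{eq:W} with $\Psi(K)=\Phi(F_0-K)$, and use $F_0-K'=A+G\otimes\omega_C$.
\end{proof}

\section{Proofs of Theorems \ref{th:main}, \ref{th:product} and \ref{th:birational}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th:main} (Blowup formula)}
Define
\[
\sN_\rho(u;\Phi)=\sum_{\beta,n,d}q^nv^\beta\bigl((-1)^{\rho-1}u\bigr)^d\int_{[\cN(\beta,n;\rho,d)]^\vir}\Phi(J,Q),\qquad \sN_{-1}=0 .
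\]

\begin{proposition}\label{prop:recursion}
For $\rho\ge0$ we have, coefficient by coefficient,
\begin{align*}
\sN_\rho(u;\Phi)={}&\bigl(y^{1-g}(-u)^{-c}v^{[C]}\bigr)^{\rho}\;\sN_\rho\bigl(yu;\sS_0(u)\Phi\bigr)\\
&+\bigl(q^{1-g}(-u)^{-\delta}v^{[C]}\bigr)^{\rho-1}\;\sN_{\rho-1}\bigl(yu;\sS_1(u)\Phi\bigr).
\end{align*}
\end{proposition}
\begin{proof}
Apply Theorem \ref{th:transfer} over $B=I_n(X,\beta)$, using Lemma \ref{lem:admissible}. Descendents of the universal ideal are pulled back from $B$, so they may be inserted on both sides. By Proposition \ref{prop:nested}, the left side is an integral over $\cN(\beta,n;\rho,d)$. The right side is a sum of integrals over the spaces
\[
\cN\bigl(\beta-\rho'[C],\ n-d'-\rho'(1-g);\ \rho',d'\bigr).
\]
Let $(J,Q)$ be the universal pair on one of the latter. The ideal pulled back from $B$ is $J-i_*Q$. Moreover $G=Q\otimes\det N^\vee$ and $G\otimes\omega_C=Q\otimes K_X$. By \eqref{eq:selfint}, the class $A$ has the same Chern character as the one in the introduction. Its degree is $\rho'(2-2g)$.

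In the first case of Theorem \ref{th:transfer}, we have
\[
\rho'=\rho,\qquad d=d'-\rho c+m,\qquad \rk\chi(G,\kappa-\kappa')\equiv d'+\rho(m+\delta+1-g)\pmod2 .
\]
In the second case, we have
\[
\rho'=\rho-1,\qquad d=d'-\rho'\delta-m,\qquad \rk\chi(G,\kappa-\kappa')=\rho'm .
\]
Multiply by $q^nv^\beta((-1)^{\rho-1}u)^d$ and sum. Since $c\equiv\delta\pmod 2$, the two cases give the two terms of the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Put $u_k=y^kw$. Start from $\sN_\rho(u_{1-\rho};D_\rho)$ and apply Proposition \ref{prop:recursion} repeatedly, so that step $k$ uses the parameter $u_k$.

\emph{The prefactors.} Consider a term in which the rank has dropped to zero. The steps at which $\sS_1$ was used are $k_\rho<\dots<k_1$, where $k_r=\lambda_r-r+1$ for a unique partition $\lambda$. The rank after step $k$ is the number of $r$ with $k_r>k$. Since
\[
q^{1-g}(-u)^{-\delta}=y^{1-g}(-u)^{-c}\cdot(-u^2)^{1-g},
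\]
the product of all prefactors is
\[
\Pi_\lambda=\prod_{r=1}^\rho\Bigl((-u_{k_r}^2)^{(1-g)(r-1)}\prod_{1-\rho\le k<k_r}y^{1-g}(-u_k)^{-c}v^{[C]}\Bigr).
\]
The integers $1-r\le k<k_r$ are the numbers $s-r$ for the boxes $(r,s)$ of row $r$. Hence $\Pi_\lambda=\mathsf m_\lambda\Pi_\emptyset$. Summing the exponents gives
\[
\Pi_\emptyset=q^{(1-g)\binom\rho2}\,y^{-\delta\binom\rho3}\,(-u_{1-\rho})^{-\delta\binom\rho2}\,v^{\binom\rho2[C]} .
\]
We have $\rho\binom\rho2\equiv\binom\rho3\pmod2$. So, in the notation of Proposition \ref{prop:blowup},
\[
q^{n_\rho}v^{\beta_\rho}\bigl((-1)^{\rho-1}u_{1-\rho}\bigr)^{d_\rho}=\Pi_\emptyset\cdot q^nv^{p_*\bh}w^{-E\cdot\bh}.
\]
By that proposition, the coefficient of this monomial in $\sN_\rho(u_{1-\rho};D_\rho)$ is $\langle D\rangle^Y_{n,\bh}$.

\emph{Termination.} Fix this monomial, and stop after step $l$. Each step that leaves the rank positive contributes a positive power of $v^{[C]}$. So for large $l$ only terms of final rank zero contribute, and they involve finitely many $\lambda$.

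A term chooses a power $u_k^{e_k}$ from the operator at each step $k\le l$, and a power $u_{l+1}^{e_{l+1}}$ from the final series. Thus $e_{l+1}$ is the degree of the final sheaf $Q$. Put $s_k=-\sum_{k'\le k}e_{k'}$ and $s_\infty=s_{l+1}$. Then
\[
\prod_ku_k^{e_k}=w^{-s_\infty}\;y^{(\rho-1)s_\infty+\sum_{k\le l}(s_k-s_\infty)} .
\]
For a fixed sequence of operators, the exponent of $w$ determines $s_\infty$. The exponent of $y$ is bounded above, because $I_{n'}(X,\beta')$ is empty for $n'\ll0$. The operators up to step $k$ change the degree of the insertion by $s_k$, so $s_k\ge-\deg D$ in a nonzero term. Hence there are finitely many terms for each $l$, and the iteration is legitimate.

For $k>k_1$ we have $e_k\ge0$, so from step $k_1$ on the sequence $s_k$ decreases to $s_\infty$. The bound on the exponent of $y$ then leaves finitely many sequences, independently of $l$. In all of them $e_k=0$ for large $k$. So for large $l$ the final $Q$ is zero, the final integral is over a Hilbert scheme of $X$, and the sum no longer changes. It is the coefficient in the theorem.
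\end{proof}

\subsection{Proof of Theorem \ref{th:product} (Product formula)}
Fix a point $o\in C$, and put $P(\zeta)=\sum_k(-1)^kc_k(Q_o)\zeta^{-k}$.

\begin{lemma}\label{lem:scalar}
Specialize to $\ch(i^*J)=1$, and let $\Phi$ be a polynomial in the coefficients of $P$. Then
\[
(\sS_0(u)\Phi)(P)=\Phi\Bigl(\frac{P(\zeta)}{1-u/\zeta}\Bigr),\qquad
(\sS_1(u)\Phi)(P)=P(u)^{2-2g}\,\Phi(P).
\]
\end{lemma}
\begin{proof}
Under this specialization, $\ch(A)=1+(2-2g)\,[o]\,\ch(Q_o)$. In particular $\ch(A_o)=1$.

For the first formula, consider the operator
\[
(\mathsf E\Psi)(K)=\int_C\Res_z\frac{\Psi(K-\cO_xe^z)}{\Eu(K_x^\vee e^z)}
\]
on descendent polynomials in a rank one class $K$. By definition, $\langle\Psi(A-T)\rangle^+_{A,m}=(\mathsf E^m\Psi)(A)/m!$. Put $a(\zeta)=\Eu(K_o^\vee e^\zeta)$, and let $\eta\in H^2(C)$ be the class of the locus $x=o$. Subtracting $\cO_xe^z$ from $K$ multiplies $a(\zeta)$ by $1+\eta/(\zeta-z)$.

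We have $\eta^2=0$ and $\mathsf E1=\int_C1=0$. So $\mathsf E$ acts as a derivation on polynomials in the coefficients of $a$. Since $1/a(z)$ contains only negative powers of $z$,
\[
\mathsf E\,a(\zeta)=a(\zeta)\Res_z\frac1{(\zeta-z)\,a(z)}=1 .
\]
Thus $\exp(-u\mathsf E)$ replaces $a(\zeta)=\zeta$ by $\zeta-u$. For $T=A-K$ this means $\Eu(T_o^\vee e^\zeta)=\zeta/(\zeta-u)$, which is the first formula.

For the second formula, take $A=L_0\oplus\bigoplus_{l=1}^m\cO_{x_l}e^{h_l}$ over $(\mathbb P^m)^m$, where the $x_l$ are fixed distinct points different from $o$. The torsion subsheaves $T$ are the partial sums of the skyscrapers. They are rigid and satisfy $T_o=0$. The obstruction bundle $\Ext^1(T,A/T)$ has Chern roots $-h_l$, one for each summand of $T$. By Lemma \ref{lem:quot},
\[
\sum_ku^{-k}\langle\Psi(T_o)\rangle^-_{A,k}=\Psi(0)\prod_l(1-h_l/u).
\]
The power sums of the $h_l$ are independent in bounded degree for large $m$, and $\deg L_0$ is arbitrary. So the identity holds for every class with $\ch(A)=1+[o]\,\xi$, once $\sum_lh_l^k/k!$ is replaced by $\xi_k$ for $k\ge1$. Take $\xi=(2-2g)\ch(Q_o)$.
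\end{proof}

\begin{proof}[Proof of Theorem \ref{th:product}]
Let $D$ be the insertion on $Y$ and $D^X$ the one on $X$. Since $i^*\gamma_a=0$, we have $D_\rho(J,Q)=D^X(J)=D^X(J-i_*Q)$. Hence $\sB_\lambda D_\rho=D^X\cdot\sB_\lambda1$.

The coefficient of $w^{-k}$ in $\sB_\lambda1$ has degree $k$, so it vanishes for $k<0$. We need the coefficient of $w^0$ in $\mathsf m_\lambda\sB_\lambda1$, for which $k=-c|\lambda|$. So only the part of degree zero contributes, and if $c>0$ only $\lambda=\emptyset$ contributes.

The part of degree zero is obtained by setting $\ch(i^*J)=1$. By \eqref{eq:selfint}, this commutes with both operators. Lemma \ref{lem:scalar} gives the value
\[
\prod_{\substack{1-\rho\le k<l\\ \epsilon_k=1,\ \epsilon_l=0}}(1-y^{l-k})^{2g-2}.
\]
Let $\rho\to\infty$, and put $\Sigma=\{\lambda_r-r+1:r\ge1\}$. For $m\ge1$ we have
\[
\#\{k\in\Sigma:k+m\notin\Sigma\}=m+\#\{k\notin\Sigma:k+m\in\Sigma\},
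\]
because the difference is one in each residue class modulo $m$. The last term counts the hooks of $\lambda$ of length $m$. So the product converges $y$-adically to
\[
M(y)^{2-2g}\prod_{\square\in\lambda}(1-y^{h(\square)})^{2g-2}.
\]
Multiply by $\mathsf m_\lambda$ and apply Theorem \ref{th:main} to each coefficient.
\end{proof}

\subsection{Proof of Theorem \ref{th:birational} (Birational threefolds)}
Take $\bh=p^!\beta$ in Theorem \ref{th:main}. The terms with $\lambda\ne\emptyset$ are invariants of $X$ in the smaller classes $\beta-|\lambda|[C]$.

For $\lambda=\emptyset$, a term carries the monomial $\prod_k(y^kw)^{e_k}$, with $e_k\le0$ for $k\le0$ and $e_k\ge0$ for $k\ge1$. Also $\sum_ke_k=0$. The exponent of $y$ is therefore positive unless all $e_k$ vanish. So every term but one is an invariant of $I_{n'}(X,\beta)$ with $n'<n$.

The remaining term evaluates $D_\rho$ on the result of applying the substitution
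\[
(J,Q)\longmapsto(J-i_*Q,\ i^*J+Q\otimes\det N^\vee)
\]
$\rho$ times to $(J,0)$. The excess intersection formula gives
\[
p^*i_*Q=j_*\bigl(\pi^*Q\otimes(\cO_E-\pi^*\det N^\vee\otimes\cO_E(E))\bigr).
\]
Together with \eqref{eq:selfint}, it shows that on Chern characters the substitution turns $\mathsf F(J,Q)$ into
\[
p^*J-j_*\pi^*Q=\mathsf F(J,Q)\otimes\cO(-E).
\]
Since $\mathsf F(J,0)=p^*J\otimes\cO(E)$, the remaining term is the integral of $D(p^*J)$ over $I_n(X,\beta)$.

Given a descendent polynomial $D^X$ on $X$, take $D(I)=D^X(p_*I)$. We obtain
\[
\langle D\rangle^Y_{n,p^!\beta}=\langle D^X\rangle^X_{n,\beta}+\text{finitely many invariants of $X$ with smaller }(\deg\beta,n),
\]
where pairs are ordered lexicographically. For fixed $\deg\beta$, the Hilbert schemes are empty when $n\ll0$. So these equations can be solved by induction, which proves the first assertion.

By weak factorization \cite{AKMW}, birational smooth projective threefolds are connected by blowups and blowdowns of smooth projective threefolds along points and smooth curves. It remains to treat a point $x\in X$. Choose a smooth curve $C$ through $x$. The blowup of the product ideal $I_xI_C$ has two descriptions. It is the blowup of $\mathrm{Bl}_CX$ along the fibre over $x$. It is also the blowup of $\mathrm{Bl}_xX$ along the strict transform of $C$. So $\mathrm{Bl}_xX$ is obtained from $X$ by two blowups and one blowdown along smooth curves. \qed

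\end{document}
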